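\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}

\renewcommand{\a}{\alpha}
\renewcommand{\O}{\Omega}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Association schemes with bounded products]{On the rank of association schemes \\ with bounded products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\X$ be a finite association scheme, not necessarily commutative. The width of $\X$ is the largest number of relations in the complex product of two relations. If $\X$ comes from a transitive permutation group, then its width is at most the subrank of the group. A conjecture of Cameron from the 1970s asserts that the rank of a primitive group is bounded in terms of its subrank, unless a point stabiliser has a regular orbit. We solve the corresponding problem for arbitrary schemes, assuming neither a group action nor primitivity: a scheme has bounded width if and only if it has a closed subset of bounded size whose quotient has bounded valencies. Moreover, a primitive scheme of width $m$ has rank at most $m^2$ unless all of its valencies are at most $m^{10m^6}$. For groups, this gives a stronger form of Cameron's conjecture, in which the hypothesis only concerns products of double cosets. The proofs do not use the classification of finite simple groups.
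\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $G \leqs {\rm Sym}(\O)$ be a finite transitive permutation group and let $H = G_{\a}$. The orbits of $H$ are the \emph{suborbits} of $G$, and their number is the \emph{rank}. Each suborbit is a transitive $H$-set and so has a rank of its own. The largest of these ranks is the \emph{subrank} of $G$. The relationship between the two parameters has its origins in a theorem of Manning \cite{Man} (see \cite[Theorem 17.7]{Wie}): if $G$ is primitive and $H$ is $2$-transitive on a largest suborbit, of length at least $3$, then $G$ has rank $2$. Cameron \cite{Cam72, Cam74} studied the general problem of bounding the rank in terms of the subrank. He conjectured that a primitive group of subrank $m$ either has rank bounded by a function of $m$, or has a point stabiliser of order $m$ acting regularly on a suborbit.

Manning's theorem can be proved by counting paths in orbital graphs, and this suggests that the problem belongs to the theory of association schemes. Recall that a (finite) \emph{association scheme}, or homogeneous coherent configuration, is a pair $\X = (\O,S)$, where $S$ is a partition of $\O \times \O$ into \emph{relations} with the following properties. The diagonal is a relation, and the transpose $s^*$ of a relation $s$ is a relation. In addition, for $r,s,t \in S$ the number
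\[
p_{rs}^t = |\{ y \in \O \,:\, (x,y) \in r,\ (y,z) \in s\}|
\]
is the same for all $(x,z) \in t$. The \emph{rank} of $\X$ is $|S|$. We write $s(x) = \{y \,:\, (x,y) \in s\}$, and the \emph{valency} of $s$ is $n_s = |s(x)|$. The \emph{complex product} of $r$ and $s$ is the set $rs = \{t \in S \,:\, p_{rs}^t>0\}$, and we define the \emph{width} of $\X$ to be
\[
\max\{|rs| \,:\, r,s \in S\}.
\]
The orbits of $G$ on $\O \times \O$ form a scheme with the same rank as $G$, whose width is at most the subrank of $G$ (see Lemma \ref{l:subrank}). The width may be far smaller. For instance, ${\rm AGL}_1(q)$ has subrank $q-1$ and width at most $2$.

A subset $E \subseteq S$ is \emph{closed} if the union of its members is an equivalence relation, and $\X$ is \emph{primitive} if the only equivalence relations obtained in this way are equality and $\O \times \O$. The classes of a closed subset $E$ are the points of a \emph{quotient scheme} $\X/E$ (see \cite{Z}). We can now ask whether the rank of a primitive scheme with large valencies is bounded in terms of its width, and more generally, which schemes have bounded width. Cameron's conjecture was formulated for groups, and we do not know of a statement of these wider questions in print. A scheme need not have any nontrivial automorphisms, so the O'Nan--Scott theorem and the classification of finite simple groups are not available. As in Babai's work \cite{Bab} on primitive coherent configurations, one has to argue with the regularity conditions alone.

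Our main theorem answers both questions.

\begin{theorem}\label{t:main}
Let $\X$ be an association scheme of width at most $m$, where $m \geqs 2$.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] There is a closed subset $E$ with $|E| \leqs m^3$ such that every valency of $\X/E$ is at most $m^{10m^6}$.
\item[{\rm (ii)}] If $\X$ is primitive, then either its rank is at most $m^2$, or every valency of $\X$ is at most $m^{10m^6}$.
\end{itemize}
Conversely, if a scheme has a closed subset of size at most $a$, and every valency of the quotient is at most $b$, then its width is at most $a^2b^2$.
\end{theorem}

Neither alternative in (ii) can be omitted. For $q \geqs 3$, the Hamming scheme on words of length $m-1$ over an alphabet of size $q$ is primitive, with rank and width $m$, and its nontrivial valencies grow with $q$. On the other hand, for a prime $p \equiv 1 \pmod{m}$, the scheme of the Frobenius group $Z_p{:}Z_m$ is primitive, with width at most $m$ and rank $1+(p-1)/m$. We do not claim that the bounds in the theorem are optimal.

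Our second result has a hypothesis on one relation only, as in Manning's theorem. For $R \subseteq S$, we write $n_R$ for the sum of the valencies of the relations in $R$.

\begin{theorem}\label{t:one}
For each $m \geqs 2$ there is a constant $c(m)$ with the following property. Let $(\O,S)$ be a primitive association scheme and let $s \in S$ have valency $k$. Suppose that
\[
|ss^*| \leqs m, \quad n_{ss^*} \leqs mk, \quad n_{s^*s} \leqs mk.
\]
Then either $k \leqs c(m)$ or $|\O| \leqs 2mk$.
\end{theorem}

In particular, this applies whenever $s$ has maximal valency and both $ss^*$ and $s^*s$ contain at most $m$ relations.

For the scheme of a group $G$, the relations correspond to the double cosets of $H$, and the width is the largest number of double cosets in a set of the form $HxHyH$. In this setting we can say more about the case of bounded valencies.

\begin{theorem}\label{t:groups}
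There is a function $F$ such that the following hold for every finite primitive group $G \leqs {\rm Sym}(\O)$ with point stabiliser $H$.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] Suppose that each set $HxHyH$ is a union of at most $m$ double cosets of $H$. Then either $G$ has rank at most $F(m)$, or $|H| \leqs m$ and $H$ has a regular orbit.
\item[{\rm (ii)}] Suppose that $H$ has rank at most $m$ on a largest suborbit $\Delta$, and also on the suborbit paired with $\Delta$. Then either $|\O| \leqs F(m)|\Delta|$, or $|H| \leqs m$ and $H$ is regular on $\Delta$.
\end{itemize}
\end{theorem}

Cameron's conjecture is a special case of (i), since a regular $H$-set has rank $|H|$.

Let us outline the proof of Theorem \ref{t:main}. Fix a relation $s$ of maximal valency $k$, and attach to each point $x$ the function $f_x(w) = |s(x) \cap s(w)|/k$. This is an average of $k$ indicator functions, so it is well approximated by the average of a small random sample of them. Since the width is bounded, many points have to share the same sample, and so there is a union of relations $T$, of valency comparable to $k$, along which $f_x$ hardly changes. It follows that the number of walks of type $s,s^*,s$ from $x$ to a given point changes very little when $x$ moves along $T$. But this number takes at most $m^2$ nonzero values. There is therefore a gap between two consecutive values which no step in $T$ can cross, and this confines the closed subset generated by $T$.

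The sampling step is an adaptation of the almost-periodicity method of Croot and Sisask \cite{CS}. Related results were proved by Sanders \cite{San} for subsets of groups, and by Hrushovski \cite{Hr} for approximate equivalence relations. To deduce Theorem \ref{t:groups}, we first bound $|H|$ by a finite version of an argument of Schlichting \cite{Sch} and Bergman and Lenstra \cite{BL}. We then find a regular suborbit by showing that the fixed point sets of the nontrivial elements of $H$ do not cover $\O$. This is a standard device; see \cite{BLee} for its use in the study of the actions of $H$ on its orbits.

\section{Proof of Theorem \ref{t:main}}\label{s:main}

Let $\X = (\O,S)$ be an association scheme. We write $A_s$ for the adjacency matrix of $s \in S$, and $\A$ for the complex span of these matrices. Then $\A$ is closed under products and conjugate transposes, and the $(x,y)$-entry of a matrix in $\A$ depends only on the relation containing $(x,y)$. Note that $n_{s^*} = n_s$.

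The complex product extends to an associative product on the subsets of $S$, which corresponds to composition of binary relations. If $\X$ has width at most $m$, then
\begin{equation}\label{e:prod}
|RR'| \leqs m|R||R'| \quad \mbox{for all $R,R' \subseteq S$.}
\end{equation}

Suppose that $T \subseteq S$ is closed under transposition, and regard its union as a graph on $\O$. The connected components of this graph are the classes of a closed subset, since the pairs of points in a common component form the support of a large power of $I+\sum_{t \in T}A_t$. Finally, if $E$ is closed then each of its classes has $n_E$ points. The relations of $\X/E$ correspond to the sets $ErE$ with $r \in S$, and the relation corresponding to $ErE$ has valency $n_{ErE}/n_E$.

Fix $s \in S$, and put $k = n_s$ and $A = A_s$. We give $\mathbb{R}^{\O}$ its standard inner product. For $u \in \O$, let $e_u$ be the indicator function of $s^*(u)$, so that $\|e_u\|^2 = k$. For $x \in \O$, set
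\[
f_x = \frac{1}{k}\sum_{u \in s(x)}e_u.
\]
Thus $f_x(w) = |s(x) \cap s(w)|/k = f_w(x)$, and $\sum_w f_x(w) = k$. Since $\la f_x,f_y\ra$ is the $(x,y)$-entry of $(AA^{\top})^2/k^2$, the norm $\|f_x\|$ is independent of $x$, and $\|f_x-f_y\|$ depends only on the relation containing $(x,y)$.

\begin{lem}\label{l:sample}
Suppose that $n_{ss^*} \leqs mk$ and $n_{s^*s} \leqs mk$.
\begin{itemize}\addtolength{\itemsep}{0.2\baselineskip}
\item[{\rm (i)}] We have $\|f_x\|^2 \geqs k/m$ for all $x \in \O$.
\item[{\rm (ii)}] Given $z \in \O$ and an integer $\ell \geqs 1$, there is a subset $X \subseteq s^*(z)$ such that
\[
|X| \geqs \frac{k}{2m^{\ell}} \quad \mbox{and} \quad \|f_x-f_y\|^2 \leqs \frac{8k}{\ell} \;\; \mbox{for all $x,y \in X$.}
\]
\end{itemize}
\end{lem}

\begin{proof}
The function $f_x$ has sum $k$ and its support has $n_{ss^*} \leqs mk$ points, so (i) follows from the Cauchy--Schwarz inequality.

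For (ii), let $x \in s^*(z)$. Call a tuple $(u_1, \ldots, u_{\ell}) \in s(x)^{\ell}$ \emph{good} for $x$ if
\[
\Big\| \frac{1}{\ell}\sum_{i=1}^{\ell}e_{u_i} - f_x \Big\|^2 \leqs \frac{2k}{\ell}.
\]
If the $u_i$ are chosen independently and uniformly from $s(x)$, then the vectors $e_{u_i}-f_x$ are independent with mean zero. The left hand side therefore has expectation $(k-\|f_x\|^2)/\ell \leqs k/\ell$. By Markov's inequality, at least $k^{\ell}/2$ tuples are good for $x$.

The union $Y$ of the sets $s(x)$ with $x \in s^*(z)$ has $n_{s^*s} \leqs mk$ points. There are $k$ choices for $x$, and every tuple under consideration lies in $Y^{\ell}$. Hence some tuple is good for at least
\[
\frac{k \cdot k^{\ell}/2}{(mk)^{\ell}} = \frac{k}{2m^{\ell}}
\]
points of $s^*(z)$. Let $X$ be the set of these points. The triangle inequality gives $\|f_x-f_y\| \leqs 2\sqrt{2k/\ell}$ for all $x,y \in X$, as required.
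\end{proof}

The next result is the main step.

\begin{prop}\label{p:closed}
Suppose that $\X$ has width at most $m$ and that $s$ has maximal valency. Set $\ell = 9m^6$. Then there is a closed subset $E$ such that
\[
n_E \geqs \frac{k}{2m^{\ell}} \quad \mbox{and} \quad Es \subseteq ss^*s.
\]
\end{prop}

\begin{proof}
Each of $ss^*$ and $s^*s$ consists of at most $m$ relations of valency at most $k$, so Lemma \ref{l:sample} applies. Let $T$ be the set of relations whose pairs $(x,y)$ satisfy $\|f_x-f_y\|^2 \leqs 8k/\ell$. This set is closed under transposition. Let $E$ be the closed subset whose classes are the connected components of $T$. The set $X$ in Lemma \ref{l:sample}(ii) lies in a single class, which gives the bound on $n_E$.

For $x,u \in \O$, define
\[
g(x,u) = \frac{\la f_x,e_u\ra}{k}.
\]
This is the $(x,u)$-entry of $AA^{\top}A/k^2$. So $g$ is non-negative, it is constant on each relation, and it is positive precisely on the relations in $ss^*s$. By \eqref{e:prod}, it takes at most $m^2$ positive values. Let $\gamma$ be its value on $s$. By averaging over $u \in s(x)$ and applying Lemma \ref{l:sample}(i), we get
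\[
\gamma = \frac{\|f_x\|^2}{k} \geqs \frac{1}{m}.
\]
Put $\gamma_0 = 0$, and let $\gamma_1 < \cdots < \gamma_j = \gamma$ be the positive values of $g$ that do not exceed $\gamma$. Since $j \leqs m^2$, there is an index $i \geqs 1$ with
\begin{equation}\label{e:gap}
\gamma_i - \gamma_{i-1} \geqs \frac{1}{m^3}.
\end{equation}
On the other hand, if $(x,y)$ lies in a relation in $T$, then for every $u \in \O$ we have
\begin{equation}\label{e:step}
|g(x,u)-g(y,u)| \leqs \frac{\|f_x-f_y\|\,\|e_u\|}{k} \leqs \sqrt{\frac{8}{\ell}} < \frac{1}{m^3}.
\end{equation}

Fix $u \in \O$ and set $U = \{x \in \O \,:\, g(x,u) \geqs \gamma_i\}$. Every $y \notin U$ satisfies $g(y,u) \leqs \gamma_{i-1}$, so \eqref{e:gap} and \eqref{e:step} show that no edge of $T$ leaves $U$. Thus $U$ is a union of $E$-classes, and it contains $s^*(u)$. Consequently, $g(x,u)>0$ whenever the class of $x$ meets $s^*(u)$. This is the statement that $Es \subseteq ss^*s$.
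\end{proof}

\begin{prop}\label{p:direct}
Parts (i) and (ii) of Theorem \ref{t:main} hold.
\end{prop}

\begin{proof}
Take $s$, $\ell$ and $E$ as in Proposition \ref{p:closed}. Since $ss^*$ contains the diagonal, we have
\[
E \subseteq Ess^* \subseteq ss^*ss^*,
\]
and thus $|E| \leqs m^3$ by \eqref{e:prod}. For any $r \in S$, two more applications of \eqref{e:prod} give $|ErE| \leqs m^2|E|^2 \leqs m^8$. The corresponding relation of $\X/E$ therefore has valency
\[
\frac{n_{ErE}}{n_E} \leqs \frac{m^8k}{n_E} \leqs 2m^{\ell+8} \leqs m^{10m^6}.
\]
This proves (i).

Now assume that $\X$ is primitive. If the $E$-classes are singletons, then $\X/E$ is isomorphic to $\X$ and (i) bounds the valencies. Otherwise $E = S$. In this case $S = Es \subseteq ss^*s$, so the rank is at most $m^2$.
\end{proof}

It remains to establish the converse. For the rest of the section, $E$ is a closed subset with $|E| \leqs a$, and every valency of $\X/E$ is at most $b$.

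\begin{lem}\label{l:double}
We have $|ErE| \leqs a^2b$ for all $r \in S$.
\end{lem}

\begin{proof}
Let $\A_E$ be the span of the matrices $A_t$ with $t \in E$. This is a $*$-subalgebra of $\A$ containing $I$. Its elements are block diagonal with respect to the $E$-classes, and the block diagonal part of any matrix in $\A$ lies in $\A_E$. Write $I$ as a sum of pairwise orthogonal minimal self-adjoint projections of $\A_E$. There are at most $a$ of these, and each such projection $P$ satisfies $P\A_EP = \mathbb{C}P$. The diagonal entries of $P$ are all equal, so its diagonal blocks have the same trace, and hence the same rank $d_P \geqs 1$.

Let $W$ be the span of the matrices $A_t$ with $t \in ErE$. Then $W$ is an $\A_E$-bimodule of dimension $|ErE|$, and it is the sum of at most $a^2$ subspaces $PWQ$, where $P$ and $Q$ run through the chosen projections. So it is enough to show that $w = \dim PWQ$ is at most $b$.

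Choose a basis $U_1, \ldots, U_w$ of $PWQ$ with $\tr(U_iU_j^*) = \delta_{ij}$. The block diagonal part of $U_iU_j^*$ lies in $P\A_EP$ and has trace $\delta_{ij}$, so it is equal to $\delta_{ij}P/\tr(P)$. Let $B$ be an $E$-class and let $I_B$ be the diagonal projection onto the coordinates in $B$. Then
\[
(I_BU_i)(I_BU_j)^* = \frac{\delta_{ij}}{\tr(P)}\,I_BP.
\]
It follows that the row spaces of the matrices $I_BU_i$ are pairwise orthogonal, each of dimension $d_P$. Every row of these matrices is fixed under right multiplication by $Q$, and is supported on the union of the classes joined to $B$ by $r$. There are at most $b$ such classes, so all of the rows lie in a space of dimension at most $bd_Q$. Therefore $wd_P \leqs bd_Q$.

The same argument applied to $r^*$, with $P$ and $Q$ interchanged, gives $wd_Q \leqs bd_P$. Multiplying the two inequalities, we conclude that $w \leqs b$.
\end{proof}

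\begin{prop}\label{p:converse}
The width of $\X$ is at most $a^2b^2$.
\end{prop}

\begin{proof}
First note that $|rs| \leqs n_s$ in any scheme. Indeed, if $t \in rs$ then $r \in ts^*$, so for a fixed pair $(x,y) \in r$ there is a point $z \in s(y)$ with $(x,z) \in t$. In particular, $\X/E$ has width at most $b$. The product of two relations of $\X$ is therefore contained in a union of at most $b$ sets of the form $EtE$, and we apply Lemma \ref{l:double}.
\end{proof}

Theorem \ref{t:main} now follows from Propositions \ref{p:direct} and \ref{p:converse}.

\section{Proof of Theorem \ref{t:one}}\label{s:one}

Here we have no bound on $|ss^*s|$, so the gap in \eqref{e:gap} is unavailable. Instead, we apply Lemma \ref{l:sample} with $m+1$ different sample sizes. Put $\ell_0 = 1$, and for $i \geqs 0$ define
\[
c_i = 2m^{\ell_i+1}, \quad R_i = 6mc_i, \quad \ell_{i+1} = 8mR_i^2.
\]
These sequences are increasing. We will show that the theorem holds with $c(m) = c_m$. So assume that its hypotheses are satisfied and that $k>c_m$. We keep the notation $f_x$ from Section \ref{s:main}.

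\begin{lem}\label{l:fat}
There is an index $i<m$ and a relation $t$ such that $n_t \geqs k/c_i$ and
\[
\|f_x-f_y\|^2 \leqs \frac{k}{mR_i^2} \quad \mbox{for all $(x,y) \in t$.}
\]
\end{lem}

\begin{proof}
Fix $z \in \O$. For $0 \leqs i \leqs m$, let $X_i \subseteq s^*(z)$ be the set given by Lemma \ref{l:sample}(ii) with $\ell = \ell_i$, and fix a point $x_i \in X_i$. Each pair $(x_i,y)$ with $y \in X_i$ lies in one of the relations in $ss^*$. So some $t_i \in ss^*$ contains at least $|X_i|/m \geqs k/c_i$ of these pairs. Thus $n_{t_i} \geqs k/c_i$, and $\|f_x-f_y\|^2 \leqs 8k/\ell_i$ for all $(x,y) \in t_i$.

Since $|ss^*| \leqs m$, we have $t_i = t_j$ for some $i<j$. This relation has the required properties, because $8k/\ell_j \leqs 8k/\ell_{i+1} = k/(mR_i^2)$.
\end{proof}

\begin{prop}\label{p:one}
We have $|\O| \leqs 2mk$.
\end{prop}

\begin{proof}
Take $i$ and $t$ as in Lemma \ref{l:fat}, and put $R = R_i$. Since $n_t>1$, the relation $t$ is not the diagonal, so the graph $t \cup t^*$ is connected by primitivity. Fix $x \in \O$ and let $B$ be the ball of radius $R$ about $x$ in this graph.

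If $y \in B$, then $\|f_x-f_y\|^2 \leqs k/m$ by the triangle inequality. Now $\|f_y\|^2 = \|f_x\|^2 \geqs k/m$ by Lemma \ref{l:sample}(i), so $\la f_x,f_y\ra \geqs k/(2m)$. All of the inner products $\la f_x,f_y\ra$ with $y \in \O$ are non-negative, and
\[
\sum_{y \in \O}\la f_x,f_y\ra = \sum_{w \in \O}f_x(w)\sum_{y \in \O}f_w(y) = k^2.
\]
Hence $|B| \leqs 2mk$.

Suppose that $B \ne \O$. Then there is a geodesic $x = y_0, y_1, \ldots, y_R$. The closed neighbourhoods of $y_0, y_3, \ldots, y_{R-3}$ are pairwise disjoint subsets of $B$. There are $R/3 = 2mc_i$ of them, and each has more than $k/c_i$ points. This gives $|B|>2mk$, which is a contradiction. Therefore $B = \O$.
\end{proof}

This establishes Theorem \ref{t:one}.

\section{Proof of Theorem \ref{t:groups}}\label{s:groups}

Let $G \leqs {\rm Sym}(\O)$ be a transitive group of degree $n$ with point stabiliser $H = G_{\a}$, and let $\X$ be the scheme formed by its orbits on $\O \times \O$. The valencies of $\X$ are the lengths of the suborbits, and $\X$ is primitive if and only if $G$ is primitive. For a relation $s$, let $\rho(s)$ be the rank of $H$ on $s(\a)$.

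\begin{lem}\label{l:subrank}
We have $|rs| \leqs \sqrt{\rho(r^*)\rho(s)}$ for all relations $r$ and $s$. In particular, the width of $\X$ is at most the subrank of $G$.
\end{lem}

\begin{proof}
By transitivity, every relation in $rs$ contains a pair in $r^*(\a) \times s(\a)$. So $|rs|$ is at most the number of $H$-orbits on this set. That number is the inner product of the permutation characters of $H$ on $r^*(\a)$ and $s(\a)$, and we apply the Cauchy--Schwarz inequality.
\end{proof}

From now on, $G$ is primitive. The following lemma is a known consequence of the theorem of Schlichting \cite{Sch} and Bergman and Lenstra \cite{BL}. We include a short proof based on their method.

\begin{lem}\label{l:stab}
If every suborbit has length at most $k$, then $|H|$ is bounded by a function of $k$.
\end{lem}

\begin{proof}
We may assume that $n>k$. For $j \geqs 1$, let $d_j$ be the least integer $d$ for which there is a nonempty set $Y$ of at most $j$ points whose pointwise stabiliser $G_{(Y)}$ has all of its orbits of length at most $d$. Then $k \geqs d_1 \geqs d_2 \geqs \cdots \geqs 1$. Put $j_0 = 1$ and $j_{i+1} = j_i(kj_i+1)$. There is an index $i<k$ with $d_{j_i} = d_{j_{i+1}}$. Write $j = j_i$, $d = d_j$ and $e = kj+1$. Choose a set $Y$ as in the definition of $d_j$ and put $K = G_{(Y)}$, so that $|H| \leqs k^{j-1}|K|$.

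Consider any $e$ conjugates of $K$, not necessarily distinct. Their intersection is the pointwise stabiliser of at most $ej = j_{i+1}$ points, so it has an orbit $O$ of length at least $d$. The orbits of each conjugate have length at most $d$, so $O$ is an orbit of every one of them. The subgroup that they generate therefore preserves $O$, and its order is at most
\[
d|H| \leqs k^j|K| < 2^{e-1}|K|.
\]
Thus we cannot choose $e$ conjugates of $K$ in turn so that each one after the first enlarges the subgroup generated by its predecessors. So the normal closure of $K$ is generated by at most $e$ conjugates, and hence it preserves a set of size $d<n$. An intransitive normal subgroup of a primitive group is trivial. We conclude that $K=1$ and $|H| \leqs k^{j_k}$.
\end{proof}

\begin{prop}\label{p:regular}
For each $k$ there is a constant $N(k)$ such that if every suborbit has length at most $k$ and $n>N(k)$, then $H$ has a regular orbit and the width of $\X$ is at least $|H|$.
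\end{prop}

\begin{proof}
Put $h = |H|$. We may assume that $h>1$. By Lemma \ref{l:stab}, it is enough to prove the conclusion when $n>(h^4)!$.

We claim that every $1 \ne g \in G$ fixes fewer than $n/h^3$ points. Suppose that this fails for some $g$. The proportion of points fixed by $g$ is $|g^G \cap H|/|g^G|$, so $|g^G| \leqs h^4$. The kernel $C$ of the conjugation action of $G$ on $g^G$ then has index at most $(h^4)!<|G|$. So $C$ is a nontrivial normal subgroup, and hence it is transitive. But $C$ centralises $g$, and so it preserves the nonempty set of fixed points of $g$. This forces $g=1$, and the claim follows.

By the claim, the fixed point sets of the nontrivial elements of $H$ do not cover $\O$. Therefore $H$ has a regular orbit $s(\a)$. Fewer than $h^3$ elements of $G$ map some point of $s(\a)$ to a different point of $s(\a)$. Applying the claim again, we find a point $z$ that is fixed by none of these elements. The $h$ pairs $(z,y)$ with $y \in s(\a)$ then lie in distinct $G$-orbits. If $r$ is the relation containing $(z,\a)$, then all of these orbits belong to $rs$, and thus $|rs| \geqs h$.
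\end{proof}

\begin{prop}\label{p:groups}
Both parts of Theorem \ref{t:groups} hold.
\end{prop}

\begin{proof}
Let $s$ be a relation of maximal valency $k$, chosen in part (ii) so that $\Delta = s(\a)$. In part (i), $\X$ has width at most $m$. In part (ii), Lemma \ref{l:subrank} shows that $|ss^*| \leqs m$ and $|s^*s| \leqs m$. If $m=1$, then in both cases $s^*s$ consists of the diagonal alone, so $k=1$ and $H=1$. We may therefore assume that $m \geqs 2$.

Consider part (i). By Theorem \ref{t:main}(ii), either the rank is at most $m^2$, or $k \leqs m^{10m^6}$. In the second case, Proposition \ref{p:regular} shows that either $n$, and hence the rank, is bounded in terms of $m$, or $H$ has a regular orbit and $|H| \leqs m$.

Finally, consider part (ii). By Theorem \ref{t:one}, either $n \leqs 2m|\Delta|$ or $k \leqs c(m)$. In the second case, Proposition \ref{p:regular} shows that either $n$ is bounded in terms of $m$, or $H$ has a regular orbit. If there is a regular orbit, then the largest suborbit $\Delta$ is regular, and so $|H| = \rho(s) \leqs m$.
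\end{proof}

\end{document}
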